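\documentclass[10pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\title{Hodge Theory for Tame Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Hodge theorem for every properly embedded submanifold of Euclidean space that is definable in the o-minimal structure $\R_{\rm an,exp}$. This class contains all smooth real affine varieties and, up to quasi-isometry, all fibred cusp and fibred boundary manifolds. No condition is placed on the curvature, and no model is assumed at infinity. For every definable weight, the space of weighted $L^2$ harmonic forms is finite dimensional. It is the image of a lower intersection cohomology group in an upper one, where both groups come from truncating a finite complex attached to the link at infinity. Its dimension is bounded in definable families.
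\end{abstract}

\section{Introduction}

On a compact manifold, harmonic forms represent cohomology. On a complete noncompact manifold, the space of $L^2$ harmonic forms need not even be finite dimensional, and Hodge theorems have been proved for one kind of end at a time. Examples are cylindrical ends \cite{APS}, Hermitian locally symmetric spaces \cite{Loo,SS}, flat ends \cite{Car}, and fibred boundary and fibred cusp ends \cite{HHM}. Iterated fibrations are treated under further hypotheses in \cite{HR,KR}. Lott \cite{Lott} proved finite dimensionality for ends of bounded curvature that are close to rays, by a reduction to ordinary differential operators.

Our starting point is the work of Hunsicker \cite{Hun}. She showed that the weighted $L^2$ harmonic forms of a fibred cusp metric are the image of one intersection cohomology group in another, with perversities determined by the weight. In the geometrically flat case the two groups fit into a long exact sequence, whose third term consists of the forms that just fail to be square integrable. We show that this description does not depend on having a fibration at infinity. It holds on every end that is tame in the following sense.

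A set or function is \emph{definable} if it is definable in $\R_{\rm an,exp}$ \cite{DMM}. That is, it is obtained from polynomials, analytic functions on compact cubes and the exponential function by Boolean operations and projections. A \emph{tame manifold} is a definable $C^1$ submanifold $M\subset\R^N$ with the induced metric. If it is closed in $\R^N$, it is complete.

For example, let $\phi:Y\to B\subset\R^a$ be an analytic fibration of compact manifolds and let $\iota$ embed $Y$ in $\R^b$. Then the maps
\[
(x,y)\mapsto(\log x,\ \phi(y),\ x\iota(y)),\qquad (x,y)\mapsto(1/x,\ \phi(y)/x,\ \iota(y))
\]
induce the fibred cusp and fibred boundary metrics near $x=0$, up to quasi-isometry. A general tame end may collapse at different rates in different places, along arbitrarily singular sets.

For a positive continuous weight $w$ we use the norm $\|\omega\|^2=\int_M|\omega|^2w\,dvol$ and the maximal domain of $d$. Let $\calH^j_{L^2}(M,w)$ be the space of closed $L^2$ $j$-forms orthogonal to the range of $d$. It is isomorphic to reduced $L^2$ cohomology, so it is a quasi-isometry invariant. If $M$ is complete and $M$ and $w$ are smooth, it is the $L^2$ kernel of the weighted Hodge Laplacian.

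A \emph{family} over a definable $C^1$ cell $T$ is a definable $C^1$ submanifold $\calX\subset T\times\R^N$ on which the projection to $T$ is a submersion, together with a definable weight on $\calX$. We write $X_t$ for its fibres, and call the family \emph{closed} if $\calX$ is closed in $T\times\R^N$.

\begin{thm}\label{finite}
For every tame manifold $M$ and every definable weight $w$, the space $\calH^*_{L^2}(M,w)$ is finite dimensional. If $M$ is bounded, the unreduced $L^2$ cohomology is finite dimensional as well. In any family these dimensions are bounded.
\end{thm}

In particular, the dimension of the space of $L^2$ harmonic forms on a regular level set of a polynomial map on $\R^N$ is bounded in terms of $N$ and the degree.

The next theorem identifies the harmonic forms. Let $M$ be closed in $\R^N$ and put $r=|z|$. For large $r_0$, the end $\{r\ge r_0\}$ is fibred by the compact links $L_r=M\cap\{|z|=r\}$. If $V'$ is a finite dimensional complex of forms on the end, let $IH^*(M,V')$ be the cohomology of the complex of forms on $M$ that agree near infinity with an element of $V'$. Thus $IH^*(M,0)=H_c^*(M)$. The intersection cohomology groups of \cite{Hun} arise when $V'$ is a truncation of the cohomology of the link by fibre degree.

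\begin{thm}\label{hodge}
Let $M$ be a tame manifold that is closed in $\R^N$, and let $w$ be a definable weight. There is a finite dimensional complex $V$ of forms on the end with the following properties.
\begin{enumerate}
\item Restriction from $V$ to each link is injective and induces an isomorphism on cohomology.
\item $V$ has a basis consisting of closed forms $e$, called \emph{singles}, and of \emph{pairs} $(e_0,e_1)$ with $de_0=e_1$. Each basis vector $e$ has a definable function $a_e(r)>0$, comparable to the density of $|e|^2w\,dvol$ with respect to $dr$.
\item Let $h(r)$ be any positive continuous function. Call a basis vector $e$
\[
\text{\emph{absolute} if }\int^\infty ha_e\,dr<\infty,\qquad
\text{\emph{relative} if }\int^\infty\frac{dr}{ha_e}<\infty .
\]
Call a pair \emph{split} if $e_0$ is relative and $e_1$ is absolute. Let $V_-$ be spanned by the absolute singles and the vectors $e_1$ of split pairs. Let $V_+$ be spanned by all basis vectors except the relative singles and the vectors $e_0$ of split pairs. Then
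\[
\calH^j_{L^2}(M,hw)\cong{\rm Im}\left(IH^j(M,V_-)\to IH^j(M,V_+)\right).
\]
\item If $V_0$ is spanned by the singles that are neither absolute nor relative, there is a long exact sequence
\[
\cdots\to V_0^{j-1}\to IH^j(M,V_-)\to IH^j(M,V_+)\to V_0^j\to\cdots .
\]
\end{enumerate}
\end{thm}

One complex $V$ serves for all radial weights $h$. For $h=e^{2cr}$ we have $V_0=0$ for all but finitely many $c$, because $r^{-1}\log a_e$ has a limit in $[-\infty,\infty]$.

For comparison, take a geometrically flat fibred cusp with fibre dimension $f$ and weight $x^{-2c}$. The role of $V$ is then played by the harmonic forms on $Y$, and $a_e=x^{f-2b}$ in fibre degree $b$. So $V_-$ and $V_+$ are the truncations $b<f/2-c$ and $b\le f/2-c$ of \cite{Hun}. Split pairs account for harmonic forms like the one on Taub--NUT space, which are invisible in ordinary cohomology. In general the pairs correspond to the eigenvalues of the link that are $o(r^{-2})$. This follows from the proof of our last theorem.

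\begin{thm}\label{eigen}
Consider a closed family whose fibres lie in a fixed ball. Let $\lambda^j_i(t)$ be the $i$th eigenvalue of the weighted Hodge Laplacian on exact $j$-forms of $X_t$. Then each $\min(1,\lambda_i^j)$ is comparable to a definable function of $t$, and for $i$ large, $\lambda^j_i$ has a positive lower bound independent of $t$.
\end{thm}

Earlier work on general tame sets concerns bounded sets or local integrability. Gromov \cite{Gr} bounded the number of small eigenvalues on functions on semialgebraic sets, and A.~and G.~Valette \cite{VV} proved uniform Poincar\'e inequalities for functions in o-minimal structures. For forms, Shartser \cite{Sh} and G.~Valette \cite{Va} treat $L^p$ cohomology of bounded semialgebraic and subanalytic manifolds when $p$ is large or, in \cite{Va}, close to $1$. Hosseini and Murata \cite{HoM} give a weak Hodge theorem for locally $L^2$ forms on piecewise algebraic spaces. Birbrair and Gol'dshtein \cite{BG} showed that the $L^2$ cohomology of a real variety need not be its classical intersection cohomology, so one must expect the truncation to depend on the metric. Our construction of $V$ is inductive, and we do not give a closed formula for it.

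Lipschitz stratifications, the usual tool in this subject, do not exist in general once the exponential function is present. We argue instead by induction on dimension, proving that the de Rham complexes of any family are uniformly approximated, up to homotopy, by finite complexes. The induction closes because the operators are constructed over the parameter space, with control in the parameter directions. A Poincar\'e lemma there makes all gluing maps constant, and what remains is a problem on intervals. The particular structure $\R_{\rm an,exp}$ is used only in Lemma \ref{ramp}; everything else uses o-minimality alone.

\section{Background}

Unless they are called $L^2$, all forms are locally flat in the sense of Whitney \cite{Wh}: the form and its differential are locally bounded. This applies also to the forms in Theorem \ref{hodge}. Such forms compute de Rham cohomology, pull back under Lipschitz maps, and satisfy the homotopy formula. Two of them glue along a hypersurface if their restrictions to it agree, and a bound by a continuous function survives restriction. A form on a closed subset means the restriction of a form on the ambient manifold.

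We use cell decomposition, monotonicity, uniform finiteness and definable choice freely \cite{vdD}. Suppose $\varphi_t$ is a definable family of functions of one variable with $|\varphi_t|\le1$. There are finite sets $B_t$ of bounded size between whose points $\varphi_t'$ is monotone and of one sign. Hence
\begin{equation}\label{der}
|\varphi_t'(y)|\le 2/\dist(y,B_t).
\end{equation}

To avoid repeated subdivision of the parameter space $T$, we fix a \emph{type} $\frakp$, that is, an ultrafilter of definable subsets of $T$. To \emph{shrink} $T$ is to replace it by a member of $\frakp$, and we do this without comment. We may take $T$ to be a cell of least dimension in $\frakp$ and identify it with an open cell. After shrinking, a definable function on $T$ is $C^1$, and of two such functions one is at least the other. Each has a limit in $[-\infty,\infty]$ along $\frakp$. The space of types is compact. So a property that passes to subcells and holds at every type holds on each cell of a finite decomposition.

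An \emph{admissible metric} on $T$ is a metric $g=\sum d\varphi_i^2$, where the $\varphi_i$ are finitely many \emph{bounded} definable functions. An estimate $|\alpha|\lesssim a$ for a form means that $|\alpha|\le Ca$ for some constant $C$ and some admissible $g$, and hence for all larger metrics. We write $\asymp$ for estimates in both directions. A \emph{band} is a set $J=\{(t,y):y_-(t)\le y\le y_+(t)\}$, where $y_-<y_+$ are bounded and definable. It carries the metric $g+dy^2$.

The first lemma is a version of the device in Gromov's proof of the Yomdin--Gromov lemma; see \cite{PW}.

\begin{lemma}\label{speed}
Let $\varphi(t,y)$ be a definable $C^1$ function. Suppose that $y$, $\varphi$ and $\partial_y\varphi$ are bounded on a definable subset of $T\times\R^k$. Then $|d_T\varphi|\lesssim1$ on that subset.
\end{lemma}

\begin{proof}
For a definable section $y(t)$ of the subset,
\begin{equation}\label{chain}
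(d_T\varphi)(t,y(t))=d\big(\varphi(t,y(t))\big)-\partial_y\varphi\cdot dy(t).
\end{equation}
Let $\Sigma_t$ be the set of all covectors $d_T\varphi(t,y)$. Suppose it is unbounded for all $t$ in a box. Choose sections $y_R(t)$, definably in $(R,t)$, for which the left side of \eqref{chain} has Euclidean length at least $R$. A uniformly bounded definable family of functions has gradients uniformly bounded in $L^1$ of the box, by monotonicity on lines. This contradicts \eqref{chain} for large $R$.

So we may assume each $\Sigma_t$ is bounded. Choose sections whose covectors form a basis of the span of $\Sigma_t$, with at least half the supremal volume. By Cramer's rule, every element of $\Sigma_t$ has coefficients at most $2$ in this basis. By \eqref{chain}, the basis is bounded in an admissible metric.
\end{proof}

\begin{lemma}\label{poincare}
Let $a>0$ be definable, and let $\alpha$ be a closed form of positive degree on $T$ with $|\alpha|\lesssim a$. Then $\alpha=d\beta$ with $|\beta|\lesssim a$.
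\end{lemma}

\begin{proof}
We use induction on $\dim T$. Write $t=(t',y)$, and shrink $T$ to a cell on which $a$ and the functions $\varphi_i$ defining $g$ are monotone in $y$. Choose signs so that all $\pm\varphi_i$ are nondecreasing. Normalise $\sum\pm\varphi_i$ on each line to a coordinate $s\in(0,1)$, oriented so that $a$ is nondecreasing. Then $|\partial_s\varphi_i|\lesssim1$. By Lemma \ref{speed}, $g\lesssim g'+ds^2$ for an admissible metric $g'$ in the variables $t'$.

In this larger metric, $\beta_0=\int_0^s\iota_{\partial_s}\alpha$ satisfies $|\beta_0|\lesssim a$. The form $\alpha-d\beta_0$ is the weak limit, as $\epsilon\to0$, of the pullbacks of $\alpha|_{s=\epsilon}$. So it is a closed form in $t'$ bounded by a multiple of $a(t',0+)\le a$. If this function vanishes we are done, and otherwise we apply the induction hypothesis.
\end{proof}

Integrals of definable functions need not be definable. The following substitute is suggested by Rosenlicht's asymptotic integration in Hardy fields of finite rank \cite{Ro}. For subanalytic integrands, part (i) follows from \cite{CLR}.

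\begin{lemma}\label{ramp}
Let $\theta$ be a positive continuous definable function on a band, and put $\Theta(t)=\int_{y_-}^{y_+}\theta\,dy$.
\begin{enumerate}
\item[(i)] $\Theta$ is comparable to a definable function, uniformly on all of $T$.
\item[(ii)] After shrinking $T$, there is a locally Lipschitz $F:J\to[0,1]$ with $F(y_-)=0$, $F(y_+)=1$ and $|dF|\lesssim\theta/\Theta$.
\end{enumerate}
\end{lemma}

We call $F$ and $1-F$ \emph{ramps} for $\theta$.

\begin{proof}
Put $f_0=e^y$ and $f_{k+1}=\theta/|\partial_y\log f_k|$, so that $f_1=\theta$. Where $f_k$ is constant in $y$, the sequence stops with $f_{k+1}=\infty$.

By \cite[Corollary 4.7]{DMM}, $\theta$ is piecewise a composition of globally subanalytic functions, $\exp$ and $\log$. Let $\xi=(\xi_1,\dots,\xi_l)$ list $y$ and the values of all the exponentials and logarithms that occur. Consider the functions that are piecewise of the form $G(t,\xi)$ with $G$ globally subanalytic. By the chain rule they are closed under $\partial_y$, so they include the $f_k$ for $k\ge1$.

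The preparation theorem \cite{Par,LR} says that finitely many positive globally subanalytic functions of $(u,v)$, $v\in\R$, are piecewise comparable to $A_k(u)|v-c(u)|^{p_k}$. Here $A_k$ and the common centre $c$ are globally subanalytic, and $p_k\in\mathbb Q$. Use this to eliminate $\xi_l,\dots,\xi_1$ in turn from the $l+1$ functions $f_2,\dots,f_{l+2}$. Where these are finite we obtain, on each piece of a finite partition, a relation
\begin{equation}\label{relation}
\prod_{k=2}^{l+2}f_k^{q_k}\asymp A(t),\qquad 0\ne q\in\mathbb Q^{l+1}.
\end{equation}
Refine the partition so that, on the intervals it cuts from $J_t$, each of $f_0,\dots,f_{l+3}$ that is finite is $C^1$ and either constant or strictly monotone.

A \emph{competitor} is a function $u=\lambda\log f_k$, with $\lambda\in\R$ and $k\le l+2$, on a subinterval of one of these intervals on which $|\partial_yu|\le\theta$. Let $m(t)$ be the supremum of the variations of competitors. Then $m$ is definable and $0<m\le\Theta$. Fix a large constant $L$. Apart from finitely many points, $J_t$ is a union of boundedly many intervals of the following three kinds.
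\begin{itemize}
\item For some $1\le k\le l+2$ we have $f_{k+1}\ge m$. Then $m\log f_k$ is a competitor, so $\log f_k$ varies by at most $1$. Hence the competitor $(\inf f_k)\log f_{k-1}$ has derivative of size at least $\theta/3$, and $\int\theta\le3m$.
\item For some $2\le k\le l+2$ we have $f_k<m$ and $f_{k+1}\le Lf_k$. Then $\theta\le L|\partial_yf_k|$, and $\int\theta\le Lm$.
\item For all $2\le k\le l+2$ we have $Lf_k<f_{k+1}<m$. The logarithmic derivative of the product in \eqref{relation} is $\sum\pm q_k\theta/f_{k+1}$. For $L$ large its first nonzero term dominates, so it has one sign and size $\gtrsim\theta/m$. Its integral is bounded by \eqref{relation}, so $\int\theta\lesssim m$.
\end{itemize}
Thus $\Theta\asymp m$, which proves (i).

For (ii), choose definably a competitor of variation at least $m/2$. Normalise it to a function $s$ with range $(0,1)$, so that $|\partial_ys|\lesssim\theta/\Theta$, and let $y=\gamma(t,s)$ be its inverse. The finitely many exceptional values of $s$ have limits along $\frakp$. So by \eqref{der} there is a fixed interval $[s_1,s_2]$ on which $\gamma$ is $C^1$ and $0<|\partial_s\gamma|\lesssim1$. Lemma \ref{speed} gives $|d_T\gamma|\lesssim1$ there. Hence $ds=(dy-d_T\gamma)/\partial_s\gamma$ has length $\lesssim\theta/\Theta$. Truncate $s$ at $s_1$ and $s_2$ and normalise again.
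\end{proof}

Finally, we need some linear algebra. A \emph{finite complex} is a finite dimensional real complex $(V,\delta)$ with a homogeneous basis and norms $|v|_t^2=\sum a_e(t)v_e^2$, where the weights $a_e$ are positive, continuous and definable. The differential does not depend on $t$. We call $V$ a \emph{model} if $\delta$ is uniformly bounded.

After shrinking $T$, the weights are totally ordered. Adding to a basis vector constant multiples of vectors of smaller weight changes the norm by a bounded factor. So Gaussian elimination gives the following two facts.
\begin{enumerate}
\item[(L1)] Every subcomplex, with the induced norm, is a finite complex up to $\asymp$. It is the image of a bounded constant graded projection, which need not commute with $\delta$.
\item[(L2)] Up to $\asymp$, we may assume that the basis consists of singles $e$ with $\delta e=0$ and pairs with $\delta e_0=e_1$. We write $a_0,a_1$ for the weights of a pair, and $\delta^{-1}$ for the map $e_1\mapsto e_0$, $e_0\mapsto0$.
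\end{enumerate}
The second is Barannikov's normal form \cite{Bar}; see \cite{LNV} for its use with Witten Laplacians.

\section{Proof of Theorem \ref{finite}}

\subsection{Finite maps}

Let $\calX$ be a closed family. Write $Q(c,r)$ for the closed cube with centre $c$ and half-side $r$, and put $Q=Q(0,1)$. For a closed box or ball $S$, which may depend definably on $t$, let $A(S)$ be the complex of forms on the part of the \emph{total space} $\calX$ that lies in $S$. A metric $g$ on $T$ gives fibrewise norms
\[
\|\omega\|_t^2=\int_{X_t\cap S}|\omega|^2_{g+|dz|^2}\;w\,dvol_{X_t}.
\]
Let $\Omega$ be the algebra of forms on $T$. A finite complex $V$ gives a complex $\Omega\otimes V$, which also has fibrewise norms. We write $D$ for all total differentials and $[\,,]$ for graded commutators.

All these objects can be pulled back by a $C^1$ map $\psi:T'\to T$, where $T'$ may have corners. An \emph{operator} is an $\Omega$-linear map that is given after every such base change, compatibly with pullback. It is \emph{bounded} if there is an admissible metric $g_0$ such that
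\[
\|R\omega\|_t\le C\|\omega\|_t\quad\text{for almost every }t\in T',
\]
for every $\psi$ and every continuous metric $g\ge\psi^*g_0$ on $T'$. The constant may depend on $\dim T'$, but not on $\psi$ or $g$. In particular, a bounded operator restricts to uniformly bounded operators on the individual fibres. The operators below are built from restriction, multiplication by forms and integration along intervals, so compatibility with pullback is automatic.

Two bounded chain maps are \emph{homotopic} if they differ by $[D,K]$ with $K$ bounded. A bounded chain map is \emph{finite} if it is homotopic to a composite $WP$ of bounded chain maps through $\Omega\otimes V$, where $V$ is a model. All three theorems rest on the following one.

\begin{thm}\label{main}
For every closed family and every type, the restriction map $A(2Q)\to A(Q)$ is finite.
\end{thm}

\begin{lemma}\label{constant}
A bounded chain map between models is homotopic to one with constant coefficients.
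\end{lemma}

\begin{proof}
The map is a matrix of forms on $T$, and the entry from $e$ to $e'$ is $\lesssim(a_e/a_{e'})^{1/2}$. Its part of highest form degree is $d$-closed. If this degree is positive, that part is $d\beta$ with $\beta$ bounded, by Lemma \ref{poincare}. Since $\delta$ is bounded, subtracting $[D,\beta]$ leaves a bounded chain map of lower form degree. A chain map of form degree zero is constant.
\end{proof}

\begin{lemma}\label{local}
Suppose that for every $z\in Q$ and $\epsilon>0$ there is $\epsilon'>0$ such that $A(Q(z,\epsilon))\to A(Q(z,\epsilon'))$ is finite. Then $A(2Q)\to A(Q)$ is finite.
\end{lemma}

\begin{proof}
Close our class of complexes under shifts and cones of bounded chain maps, using direct sum norms. Its homotopy category, with maps taken as germs along $\frakp$, is triangulated in the usual way. By Lemma \ref{constant}, the objects isomorphic to models form a triangulated subcategory. A map becomes zero in the Verdier quotient $\mathcal Q$ exactly when it factors through this subcategory \cite[Lemma 2.1.26]{Nee}, that is, when it is finite.

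For a fixed box $S\subset Q$, possibly degenerate, let $S^\epsilon$ be its closed $\epsilon$-neighbourhood in the sup norm. Put
\[
G^j(S)=\varinjlim_{\epsilon\to0}\operatorname{Hom}_{\mathcal Q}\big(A(2Q),A(S^\epsilon)[j]\big).
\]
Let a coordinate hyperplane cut $S$ into $S_1$ and $S_2$, with common face $S_{12}$. Then $A(S^\epsilon)$ is homotopy equivalent to
\[
A(S_1^\epsilon)\oplus A(S_2^\epsilon)\oplus A(S_{12}^\epsilon)[-1],\qquad
D(\omega_1,\omega_2,\eta)=(D\omega_1,D\omega_2,\omega_1-\omega_2-D\eta).
\]
Indeed, if $\chi_1+\chi_2=1$ is a subordinate Lipschitz partition of unity, then $\chi_1\omega_1+\chi_2\omega_2+d\chi_1\wedge\eta$ is inverse to restriction, with homotopy $(\chi_2\eta,-\chi_1\eta,0)$. So $G^*$ has Mayer--Vietoris sequences.

By hypothesis $G^*$ vanishes on points. Suppose it vanishes on boxes of dimension less than $\dim S$. A nonzero class on $S$ then stays nonzero on one half of $S$, and so on a nested sequence of boxes shrinking to a point. This is impossible, since the class vanishes on a neighbourhood of that point. Hence $G^*(Q)=0$, and the restriction map is zero in $\mathcal Q$.
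\end{proof}

\subsection{Complexes on intervals}

Let $J$ be a band, and let $V$ be a finite complex whose weights $a_e(t,y)$ are defined on $J$. Let $A(J,V)$ be the complex of $V$-valued forms on $J$, with $\|\omega\|_t^2=\sum_e\int a_e|\omega_e|^2dy$. Let $\ev$ be restriction to the two ends of the band. On a complex $\Omega\otimes U$, let $\ev$ be the identity.

Take a finite direct sum of complexes of these two kinds. A \emph{network} is the subcomplex defined by $\ev\omega\in\Omega\otimes R$, where $R$ is a fixed subcomplex of the space of boundary values. The differentials $\delta$ need not be bounded. This is what will allow us to glue at very small scales.

\begin{lemma}\label{network}
The identity map of a network is finite, and the factorisation $WP$ can be chosen so that $\ev W$ has constant coefficients.
\end{lemma}

\begin{proof}
\emph{Reductions.} Cutting a band in two, and matching the new boundary values, does not change the network. So by (L2) we may assume that each band carries one single or one pair. We may also assume that the weights and the product $a_0a_1$ are monotone in $y$, and that each pair is either \emph{light} ($a_1\le a_0$) or \emph{heavy} ($a_0\le a_1$).

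Suppose that for a heavy pair $\int(a_1/a_0)^{1/2}dy$ tends to infinity along $\frakp$. By Lemma \ref{ramp}(i), with variable endpoints, we can cut the band into three parts so that this integral is $\asymp1$ over each outer part. Using ramps on these parts, we get a function $\chi$ that is $0$ at the ends, is $1$ on the middle part, and has $|d\chi|^2\lesssim a_1/a_0$. Then $\chi\delta^{-1}$ and
\[
1-[D,\chi\delta^{-1}]=1-\chi-d\chi\wedge\delta^{-1}
\]
are bounded and preserve the network. So the identity factors up to homotopy through the forms that vanish on the middle part, and these again form a network. Thus we may assume that $\int(a_1/a_0)^{1/2}dy\lesssim1$ for every heavy pair.

\medskip\noindent
\emph{One summand.} For each summand $A$ we construct a model $C$, chain maps $P:A\to\Omega\otimes C$ and $W:\Omega\otimes C\to A$, and operators $K$ and $k$ such that
\begin{equation}\label{data}
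\begin{gathered}
1-WP=[D,K],\qquad \ev K=0,\qquad \ev W\text{ is constant},\\
W,\ K,\ k\ \text{ and }\ P-[D,k]\ \text{ are bounded}.
\end{gathered}
\end{equation}
The map $P$ itself may be unbounded. For $\Omega\otimes U$, let $C$ be $U$ with $a_0$ raised to $a_1$ in each heavy pair. Take $P=W=1$ and $K=0$, and let $k$ be $\delta^{-1}$ on heavy pairs and zero elsewhere.

Now let $A=A(J,V)$. For a single or a light pair put $p_e=q_e=a_e$. For both vectors of a heavy pair put $p_e=a_0$ and $q_e=a_1$. In all cases $p_e\le a_e\le q_e$ and $\int(q_e/p_e)^{1/2}dy\lesssim1$. Let $y_e$ be an end at which the monotone function $p_eq_e$ is largest, taking the same end for both vectors of a heavy pair. Then we have the Hardy inequality
\begin{equation}\label{hardy}
\int q_e|u|^2dy\lesssim\int p_e|\partial_yu|^2dy\qquad\text{if }u(y_e)=0.
\end{equation}
To see this, use the variable $s$ with $ds=(q_e/p_e)^{1/2}dy$. It has bounded range, and both sides acquire the weight $(p_eq_e)^{1/2}$, which decreases away from $y_e$. So \eqref{hardy} follows from the Cauchy--Schwarz inequality.

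Define $I\omega$ by $(I\omega)_e=\int_{y_e}^y\iota_{\partial_y}\omega_e$. It is bounded by \eqref{hardy}. Let $(\Lambda\omega)_e$ be the value of $(I\omega)_e$ at the end opposite $y_e$. By Lemma \ref{ramp}, we may choose definable weights
\[
m_e\asymp\int q_e\,dy,\qquad\kappa_e\asymp\Big(\int\frac{dy}{a_e}\Big)^{-1}.
\]
Let $V'$ be $V$ with the weights $m_e$; it is a model. Let $Z$ be the graded space $V$ with the weights $\kappa_e$. Then $\Lambda:A\to\Omega\otimes Z$ is bounded.

Let $F_e$ be a ramp for $1/a_e$ that vanishes at $y_e$. Put $\Phi(e)=F_e\,e$, except that in a heavy pair we put
\[
\Phi(e_1)=D(F_{e_0}e_0)-dF_{e_1}\,e_0 .
\]
The boundary values of $\Phi(e)$ are $0$ at $y_e$ and $e$ at the other end. We have $\int a_e|dF_e|^2\lesssim\kappa_e$, and $\kappa_{e_0}\lesssim\kappa_{e_1}$ in a heavy pair. With \eqref{hardy}, this gives $\|\Phi(e)\|^2+\|D\Phi(e)\|^2\lesssim\kappa_e$ in every case.

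Let $C=V'\oplus Z\oplus Z[-1]$, where the differential maps $Z$ identically onto $Z[-1]$. Let $W$ be the inclusion of constants on $V'$, $\Phi$ on $Z$ and $D\Phi$ on $Z[-1]$. By the homotopy formula, $P_0=1-[D,I]$ takes values in forms pulled back from $T$, that is, in $\Omega\otimes V'$. Put
\[
P=P_0+[D,\Lambda],\qquad K=I-\Phi\Lambda .
\]
Then \eqref{data} holds, provided $P_0$ is the sum of a bounded operator and the commutator of $D$ with a bounded operator.

To check this, let $G_e$ be a ramp for $q_e$, the same for both vectors of a heavy pair. Let $(E\omega)_e$ be the fibre integral of $dG_e\wedge\omega_e$, oriented so that $E$ fixes constants. Then $E$ commutes with $d$, and $m_e|(E\omega)_e|^2\lesssim\int q_e|\omega_e|^2$. So $EI:A\to\Omega\otimes V'$ is bounded by \eqref{hardy}. Since $P_0=EP_0$,
\[
P_0=E+[\delta,E]I-[D,EI].
\]
For a single or a light pair, $E$ and $\delta$ are bounded. For a heavy pair, $[\delta,E]=0$ and $E=[D,\delta^{-1}E]$, where $\delta^{-1}E$ is bounded. This proves \eqref{data}.

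\medskip\noindent
\emph{The boundary condition.} Take the direct sum of these data. Let $C_R\subset C$ be the subcomplex on which $\ev W$ takes values in $R$. By (L1) it is a model, with a bounded projection $\pi$. Since $\ev K=0$, the operator $K$ preserves the network and $\ev WP=\ev$. So $P$ maps the network to $\Omega\otimes C_R$. On the network, therefore,
\[
P':=P-[D,\pi k]=\pi(P-[D,k])-[\delta,\pi]k
\]
is a bounded chain map to $\Omega\otimes C_R$, and $1-WP'=[D,K+W\pi k]$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We use induction on the dimension $n$ of the fibres. If $n=0$, then $\calX\cap(T\times2Q)$ is a finite union of bounded definable sections, so $A(2Q)$ is a model.

Let $n>0$. Consider the hyperplane and sphere sections
\[
\frac{(X_t\cap\{z_i=x\})-c}{r},\qquad\frac{(X_t\cap\{|z-c|=r\})-c}{r},
\]
with parameters $(t,c,r,x)$ and $(t,c,r)$. Give them the weight $w$ divided by the length of the gradient on $X_t$ of the slicing function, as in the coarea formula. Over cells of regular values they are closed families of dimension $n-1$.

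By induction and compactness, we can decompose these parameter spaces into finitely many cells so that Theorem \ref{main} holds on each cell of regular values. We take $x$, respectively $r$, as the last coordinate. Let $\varphi$ stand for any of the bounded functions that define the resulting admissible metrics. By \eqref{der}, there are definable families of finite sets $B_i(t,c,r)$ and $B(t,c)$, containing the critical values and the cell boundaries, such that
\begin{equation}\label{slow}
|\partial_x\varphi|\lesssim1/\dist(x,B_i(t,c,r)),\qquad|\partial_r\varphi|\lesssim1/\dist(r,B(t,c)\cup\{0\}).
\end{equation}
Let $m\ge1$ bound the sizes of these sets, and put $\sigma=1/(10m)$.

The next lemma finds finitely many points away from which some hyperplane slicing is good. They play the role of the zero dimensional stratum of a Lipschitz stratification \cite{Par}.

\begin{lemma}\label{centres}
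There are a constant $C$ and a definable family of finite sets $\Pi_t\subset\R^N$ with the following property. If $\dist(z,\Pi_t)>C\epsilon$, then there are $i$, $r\in[\epsilon,2\epsilon]$ and $c\in Q(z,r/2)$ with $\dist(z_i,B_i(t,c,r))>\sigma r$.
\end{lemma}

\begin{proof}
We use the sup norm and suppress $t$; all bounds are uniform in $t$. Let $\Sigma_r$ be the set of $z$ for which no such $i$ and $c$ exist at the scale $r$. Consider a path in $\Sigma_r$ that starts at $z$. While it stays in $Q(z,r/2)$, we may take $c=z$ at each of its points. So each of its coordinates stays in a union of $m$ intervals of length $2\sigma r$. Hence the component of $\Sigma_r$ through $z$ lies in $Q(z,r/5)$.

Choose definable, partially defined functions $p_1(r),\dots,p_k(r)$ whose values meet every component of $\Sigma_r$. Suppose $z\in\Sigma_r$ for all $r\in[\epsilon,2\epsilon]$. Then for some $j$, the set of such $r$ with $p_j(r)\in Q(z,\epsilon)$ has measure at least $\epsilon/k$. By monotonicity, the integral of $|p_j'|$ over this set is $\lesssim\epsilon$. So the set contains a point near which $p_j$ is $C^1$ with $|p_j'|<C_1$, for a uniform constant $C_1$.

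Take the maximal intervals on which some $p_j$ is $C^1$ with $|p_j'|<C_1$, and let $\Pi$ consist of the limits of $p_j$ at their left endpoints. Then $\dist(z,\Pi)\le(1+2C_1)\epsilon$.
\end{proof}

After shrinking $T$, the set $\Pi$ consists of definable sections $p(t)$. For each one, choose a definable $\rho(p)>0$, a splitting $z=(z',z'')$ of the coordinates with $z'\in\R^n$, and a constant $L$, with the following property. For all $\epsilon\le\rho(p)$, the part of $X_t$ in the box
\begin{equation}\label{box}
|z'-p'|_\infty\le\epsilon,\qquad|z''-p''|_\infty\le L\epsilon
\end{equation}
is either empty, or is a graph of bounded slope over the $z'$-cube on which $w$ varies by a factor of at most $2$. Let $\mathcal R$ be the finite set of positive functions of $t$ consisting of the $\rho(p)$ and the elements of the sets $B(t,p)$.

We prove that Theorem \ref{main} holds for the family $(X_t-c(t))/r(t)$, for all definable $c$ and $r>0$. We use a second induction, on the number of $\rho\in\mathcal R$ with $\rho/r\to0$ along $\frakp$. The preceding constructions are unaffected by translation and scaling, so we may change coordinates to make $c=0$ and $r=1$. By Lemma \ref{local}, it suffices to treat arbitrarily small neighbourhoods of a fixed point $z^0\in Q$. Below, $\epsilon$ is a small real number independent of $t$.

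\paragraph{Case 1: no point of $\Pi$ tends to $z^0$.}
Lemma \ref{centres} gives $i$ and definable $c(t)$, $r(t)$ with $r\in[\epsilon,2\epsilon]$. Let $J$ be the band $|x-z^0_i|\le\sigma r/2$. It maps into one cell of the parameter space of hyperplane sections, and we pull back the operators from that cell. By \eqref{slow} and Lemma \ref{speed}, $\sum d\varphi^2\lesssim g+dx^2$ on $J$ for some admissible $g$. Enlarging $g$ by $|dc|^2+dr^2$, we also have
\[
g+dx^2+|d((z-c)/r)|^2\asymp g+|dz|^2 .
\]
Now integrate the fibrewise estimates in $x$. Within the slab $z_i\in J$, restriction from $Q(c,2r)$ to $Q(c,r)$ factors up to homotopy through a complex $A(J,V)$. So it is finite by Lemma \ref{network}. Both boxes contain a fixed neighbourhood of $z^0$ and lie in $Q(z^0,5\epsilon)$.

\paragraph{Case 2: $p\to z^0$ for some $p\in\Pi$ with $\rho(p)\gtrsim1$.}
Suppose the box \eqref{box} meets the fibres. By Lemma \ref{speed}, the family in this box is uniformly bi-Lipschitz over $T$ to $T\times[-\epsilon,\epsilon]^n$, and its weight is comparable to a function of $t$. Apply the homotopy $I-EI$ from the proof of Lemma \ref{network}, for the weight $1$, in each of the $n$ variables in turn. This makes the identity homotopic to an average over the cube, which is finite.

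\paragraph{Case 3: $p\to z^0$ for some $p\in\Pi$ with $\rho(p)\to0$.}
Let $r_1(t)$ be twice the largest element of $\mathcal R$ that tends to zero. Put
\[
r=|z-p|,\qquad Y=\{r\le\epsilon\},\qquad J'=[r_1,\epsilon],\qquad J=[r_1,2r_1].
\]
We show that the identity of $A(Y)$ is finite. We take $g\ge|dp|^2+dr_1^2$ throughout.

On $J'$ we have $|\partial_r\varphi|\lesssim1/r$, by \eqref{slow}. Lemma \ref{speed}, applied to $r\varphi$, gives $\sum d\varphi^2\lesssim r^{-2}(g+dr^2)$. So the operators for the sphere sections are bounded for the metric
\[
r^{-2}(g+dr^2)+|d((z-p)/r)|^2\asymp r^{-2}(g+|dz|^2).
\]
Multiplying a metric by $r^2$ multiplies the length of a $j$-form by $r^{-j}$. After absorbing powers of $r$ into the weights, we get on the shell $r\in J'$
\[
1=W_2P_2+[D,K_2],
\]
where $P_2$ maps to a complex $A(J',V)$. These operators act sphere by sphere. For the metric $g+|dz|^2$, the norms of $P_2$ and $W_2$ are $O(1)$ and the norm of $K_2$ is $O(r)$.

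The second induction hypothesis applies to the centre $p$ and the scale $2r_1$. Use the metric $g/r_1^2$ on $T$ and scale in the same way. We get a finite complex $U$ and a map $P_1:A(Y)\to\Omega\otimes U$ with
\[
1=W_1P_1+[D,K_1]\quad\text{on }\{r\le2r_1\},
\]
where $P_1$ and $W_1$ are $O(1)$ and $K_1$ is $O(r_1)$.

On the collar $r\in J$ consider $P_2W_1:\Omega\otimes U\to A(J,V)$. After scaling by $1/r_1$, this is a bounded chain map from a model to a network; here we apply Lemma \ref{speed} to $\varphi$ in the variable $r/r_1\in[1,2]$. Apply Lemmas \ref{network} and \ref{constant}, and scale back. This gives
\[
P_2W_1=f+[D,k],\qquad f=O(1),\quad k=O(r_1),\quad\ev f\text{ constant}.
\]
Now define
\[
\mathcal N=(\Omega\otimes U)\oplus A(J',V)\oplus A(J,V)[-1],\qquad D(u,\alpha,\beta)=(Du,\ D\alpha,\ fu-\alpha|_J-D\beta),
\]
with the norm of $\beta$ multiplied by $1/r_1$. Cut $J'$ at $2r_1$, and make the bounded substitution $\alpha'=\alpha-fu$ on $J$. Then $(\alpha',\beta)$ is a form on $J$ with values in the cone of the identity of $V$. The only remaining coupling is the condition $\alpha=\alpha'+fu$ at $r=2r_1$, which has constant coefficients. So $\mathcal N$ is a network.

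Let $\chi_1$ be a Lipschitz function of $r/r_1$ that is $1$ for $r\le r_1$ and $0$ for $r\ge2r_1$, and let $\chi_2=1-\chi_1$. Put
\begin{align*}
P\omega&=\big(P_1\omega,\ P_2\omega,\ -P_2K_1\omega-kP_1\omega\big),\\
W(u,\alpha,\beta)&=\chi_1W_1u+\chi_2W_2\alpha+d\chi_1\wedge\big(W_2\beta+W_2ku+K_2W_1u\big),\\
K&=\chi_1K_1+\chi_2K_2+d\chi_1\wedge K_2K_1 .
\end{align*}
These are bounded, because $|d\chi_1|\lesssim1/r_1$, while $K_1$, $K_2$ and $k$ are $O(r_1)$ on the collar. On the collar we have
\begin{gather*}
[D,P_2K_1+kP_1]=P_2-fP_1,\qquad[D,W_2k+K_2W_1]=W_1-W_2f,\\
K_2W_1P_1-W_2P_2K_1=K_2-K_1+[D,K_2K_1].
\end{gather*}
The first two identities say that $P$ and $W$ are chain maps, and the third gives $1-WP=[D,K]$. So the identity of $A(Y)$ factors up to homotopy through $\mathcal N$, and it is finite by Lemma \ref{network}. This completes both inductions. \qed

\subsection{End of proof}

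Let $M=X_t$ be a fibre of any family, and identify the cell $T$ with $\R^m$. Every closed definable set is the zero set of a definable $C^1$ function \cite[4.22]{DM}. So there is such a function $\tau\ge0$ on $T\times\R^N$ that vanishes exactly on $\overline\calX\setminus\calX$. The manifolds
\[
R^{-1}\{(z,\epsilon/\tau(t,z)):z\in X_t\}
\]
form a closed family with parameters $(t,\epsilon,R)$. Weight them so that their measure is $w\,dvol_M$.

By Theorem \ref{main} and compactness, on each fibre we have
\[
\omega=WP\omega+dK\omega+Kd\omega\quad\text{in }Q,
\]
with uniformly bounded operators and with $P$ of rank at most some fixed $b$. By local smoothing, this extends to $L^2$ forms with $L^2$ differential.

Let $E$ be a space of closed $L^2$ $j$-forms on $M$ of dimension $b+1$. For each $(\epsilon,R)$, some unit vector of $E$ is killed by $P$. It equals $d\eta$ on the set where $|z|_\infty<R$ and $\tau>\epsilon/R$. Moreover $\|\eta\|\le CR$, with lengths measured in the metric $|dz|^2+\epsilon^2|d(1/\tau)|^2$. Here we used that enlarging the metric decreases the lengths of forms.

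Let $\epsilon\to0$. The metrics converge on compact sets, so we may take weak limits. We obtain a unit vector $\omega_R\in E$ with
\[
\omega_R=d\eta_R\ \text{ on }M\cap(-R,R)^N,\qquad\|\eta_R\|\le CR .
\]
If $M$ is bounded, it follows that the unreduced cohomology has dimension at most $b$.

In general we use the linear growth cutoff argument, as in \cite{Hit}. Pass to a sequence with $\omega_R\to\omega$, and take cutoffs $\chi_R(z)=\chi(z/R)$ supported in the cube. Then
\[
d(\chi_R\eta_R)=\chi_R\omega_R+d\chi_R\wedge\eta_R .
\]
The last term is bounded in $L^2$, and its support leaves every bounded set. So the left side tends weakly to $\omega$, and the unit vector $\omega$ lies in the closure of the range of $d$. Hence $\dim\calH^j_{L^2}(M,w)\le b$. \qed

\section{Proof of Theorem \ref{hodge}}

We first improve Theorem \ref{main} to a homotopy equivalence when the fibres are compact.

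\begin{lemma}\label{equiv}
For a closed family with fibres in $Q$, and any type, there are a model $V$ with $\|\delta\|\to0$, bounded chain maps $P$ and $W$, and a bounded $K$, such that
\[
1-WP=[D,K],\qquad PW=1,\qquad KW=0 .
\]
\end{lemma}

\begin{proof}
Theorem \ref{main} gives the first identity. By Lemma \ref{constant}, $PW$ is homotopic to a constant map, which is idempotent up to homotopy. The bounded constant chain maps of $V$ form a finite dimensional algebra, in which the null-homotopic ones form an ideal. Idempotents lift modulo any ideal of such an algebra, so $PW$ is homotopic to a constant idempotent. Replace $V$ by its image, using (L1). Then $PW$ is homotopic to $1$.

By (L2), we may delete the pairs for which $a_1/a_0$ does not tend to zero, since they have bounded contractions. Now write $PW=1-[D,\beta]$. Its part of form degree zero tends to $1$, because $\|\delta\|\to0$. The rest is bounded and raises form degree. So $PW$ has a bounded inverse, which is homotopic to $1$. Replace $P$ by $(PW)^{-1}P$, and then replace the resulting $K$ by $K(1-WP)$.
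\end{proof}

Apply this lemma to the links $L_r/r$, with the coarea weights, at the type $r\to\infty$. By \eqref{der}, every admissible metric is $\lesssim dr^2/r^2$. Scaling as in Case 3, we get operators between forms on the end $\{r\ge r_0\}$ and $V$-valued forms on $[r_0,\infty)$. On the link $L_r$, the norms of $P$ and $W$ are $O(1)$ and the norm of $K$ is $O(r)$. These bounds hold link by link, so they are unaffected by the factor $h$.

Identify $V$ with the complex of forms $Wv$, for constant $v$, and choose a basis as in (L2). Parts 1 and 2 of the theorem follow from the identities of the lemma. Write $\Omega_\pm$ for the complexes that define $IH^*(M,V_\pm)$. Then $\Omega_+/\Omega_-=V_+/V_-$ is the sum of $V_0$ and the pairs that are not split, which proves Part 4.

For Part 3, absorb $h$ into the $a_e$. Let $\mathcal B$ be the closure of the range of $d$. Since $M$ is complete, it is the closure of the differentials of compactly supported forms. Let $\chi(r)$ be a cutoff that vanishes for $r\le r_0$ and is $1$ near infinity. We will use that if $e$ is not relative, there are compactly supported cutoffs $\chi_n(r)$, equal to $1$ for $r\le n$, with $\int a_e|\chi_n'|^2\to0$.

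\paragraph{The map.}
The basis vectors of $V_-$ are closed and absolute. So $\Omega_-$ is a complex of $L^2$ forms, and there is a map $\Psi$ from $IH^j(M,V_-)$ to reduced $L^2$ cohomology. We show that $\Psi$ is onto, and that it has the same kernel as the map to $IH^j(M,V_+)$.

\paragraph{Surjectivity.}
By de Rham regularisation, a reduced class has a locally flat representative $\omega$. The forms $\chi K\omega/r$ and $d(\chi K\omega)$ are in $L^2$. Cutting off between $R$ and $2R$ shows that $d(\chi K\omega)\in\mathcal B$. So we may assume that $\omega=W\alpha$ near infinity, where $\alpha$ is a closed $V$-valued $L^2$ form on the half-line.

It suffices to write $\alpha=v+\gamma$ near infinity, where $v\in V_-$ and $\gamma$ is a locally flat $L^2$ limit of differentials of forms with compact support in $(r_0,\infty)$. For then $W\gamma\in\mathcal B$ and $\omega-W\gamma\in\Omega_-$. We treat each single and each pair separately.

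For a single, $\alpha$ is a constant multiple of $e$ or has the form $f\,dr\,e$. A nonzero constant is in $L^2$ only if $e\in V_-$. The compactly supported functions of integral zero are dense in $L^2(a_e\,dr)$ if $e$ is not relative. If $e$ is relative, they are dense among the functions of integral zero, and we can make $\int f=0$ by changing $f$ on a compact set.

For a pair, $\alpha$ has the form $f\,dr\,e_1$ or $D(ue_0)$. In the first case, its truncations to compact intervals are differentials of compactly supported forms. In the second case $\int a_0|u'|^2+a_1u^2<\infty$, and we must approximate $\chi u$ in this norm by compactly supported functions.
\begin{itemize}
\item Suppose $\liminf_{r\to\infty}|u|=0$. Then ${\rm sgn}(u)(|u|-\epsilon)_+$ converges to $u$ as $\epsilon\to0$. It vanishes at a sequence of points tending to infinity, and we can cut it off at these points. This covers the case where $e_1$ is not absolute.
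\item If the pair is split, then $u$ has a limit $u_\infty$. Take $v=u_\infty e_1$ and apply the previous case to $u-u_\infty$.
\item If $e_1$ is absolute and $e_0$ is not relative, truncate $u$ at a large height and multiply by the cutoffs $\chi_n$ for $e_0$.
\end{itemize}

\paragraph{The kernel.}
Suppose $\omega\in\Omega_-$ equals $d\eta$, where $\eta=Wv$ near infinity with $v\in V_+$. Since $\delta V_+\cap V_-=0$, the vector $v$ is closed. By subtracting exact forms $d(\chi We_0)$ from $\eta$, we may assume that $v\in V_-\oplus V_0$. The part coming from $V_-$ is in $L^2$. For a single $e\in V_0$ we have $d(\chi_n\chi We)\to d(\chi We)$ in $L^2$. Hence $\omega\in\mathcal B$.

Conversely, suppose $\omega\in\Omega_-$ is the limit of $d\eta_n$, with $\eta_n$ compactly supported. Let $\overline P$ be $P$ followed by the projection to $V/V_+$. This quotient has zero differential and a basis of relative vectors. So $\theta\mapsto\int_{r_0}^\infty\overline P\theta$ is continuous on $L^2$ forms. Let $\ell_r(\eta)$ be the value at $r$ of the part of $\overline P\eta$ that contains no $dr$. Then $\ell_r$ vanishes on exact forms, and
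\[
\ell_r(\eta)=\ell_{r_0}(\eta)+\int_{r_0}^r\overline P\,d\eta .
\]
Averaging over $r$ shows that $\ell_{r_0}$ is continuous in the graph norm of $d$ on the compact manifold $M_1=\{r\le r_0+1\}$.

On $M_1$ the operator $d$ has closed range, and $M$ retracts onto $M_1$. So $\omega=d\eta$ for some form $\eta$ on $M$, and there are closed $L^2$ forms $\zeta_n$ on $M_1$ with $\eta-\eta_n-\zeta_n\to0$ in the graph norm. Since $\overline P\omega=0$ near infinity, for all large $r$ we have
\[
\ell_r(\eta)=\ell_{r_0}(\eta)+\lim_n\int_{r_0}^\infty\overline P\,d\eta_n=\lim_n\ell_{r_0}(\eta-\eta_n)=\lim_n\ell_{r_0}(\zeta_n).
\]
This lies in the finite dimensional space $\ell_{r_0}(H^*(M))$. After subtracting a closed form from $\eta$, we therefore have $\ell_r(\eta)=0$ for large $r$.

Write $P\eta=u+dr\wedge\xi$ and fix a large $R$, so that $u(R)\in V_+$. For $r\ge R$, the form $DP\eta=P\omega$ contains no $dr$, so $P\eta=u(R)+D\int_R^r\xi$. Also $K\omega=0$ there, because $KW=0$. Hence
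\[
\eta-d\Big(\chi K\eta+\chi W\int_R^r\xi\Big)=Wu(R)\quad\text{near infinity}.
\]
This is a primitive of $\omega$ in $\Omega_+$, which completes the proof. \qed

\section{Proof of Theorem \ref{eigen}}

By scaling and compactness, we may work on a cell on which Lemma \ref{equiv} holds. For an exact form $\omega$ on $X_t$, let $\nu(\omega)$ be the least norm of a primitive. The minimax principle, in the form used by Dodziuk \cite{Do}, says that
\[
(\lambda_i^j)^{-1/2}=\sup_{\dim E=i}\ \inf_{0\ne\omega\in E}\ \nu(\omega)/\|\omega\|,
\]
where $E$ ranges over spaces of exact $j$-forms. The same formula defines numbers $\mu_i^j$ for the model $V$, with $\mu_i^j=\infty$ if there is no such $E$. The finite $\mu_i^j$ are the ratios $a_1/a_0$ of the pairs with $e_1$ of degree $j$, in increasing order. So they are definable.

For exact $\omega$ we have $\omega=WP\omega+dK\omega$. Hence
\[
\nu(\omega)\le C\nu(P\omega)+C\|\omega\|,\qquad\|P\omega\|\le C\|\omega\|.
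\]
If $\nu(\omega)\ge L\|\omega\|$ on $E$ with $L\ge2C$, then $P$ is injective on $E$, and $\nu(v)\ge L|v|/(2C^2)$ on $PE$. Thus $(\lambda_i^j)^{-1/2}\lesssim1+(\mu_i^j)^{-1/2}$. The same argument, applied to $W$ and using $PW=1$, gives the reverse estimate. So $\min(1,\lambda_i^j)\asymp\min(1,\mu_i^j)$, and the right side is $1$ for $i>\dim V$. \qed

\end{document}
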